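\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dn}{\mathfrak d}
\newcommand{\rt}{\mathfrak r}
\newcommand{\sz}{\mathsf z}
\newcommand{\sa}{\mathsf a}
\newcommand{\sk}{\mathsf k}
\newcommand{\bk}{\mathbf k}
\newcommand{\bi}{\mathbf i}
\newcommand{\D}{\mathrm D}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\title{Variance renormalization for the generalized KPZ equation}
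\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider generalized KPZ systems driven by a Gaussian noise so rough that the associated stochastic objects have infinite variance. We show that, once the mollified noise is multiplied by an explicit vanishing constant and local counterterms are added, the solutions converge in law. The limit solves a generalized KPZ system driven by new white noises, which act along the covariant derivatives of the original vector fields. The result holds at the variance threshold and for every rougher noise, for space-time noise in one dimension and for spatial noise in dimensions up to three. The proof uses the Polchinski flow in coordinates given by elementary differentials.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper concerns systems of generalized Kardar--Parisi--Zhang (gKPZ) type,
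\begin{equation}\label{eq:formal}
(\partial_t-\Delta)u=f_\bullet(u,\nabla u)+\sum_{i=1}^J\sigma_i(u)\,\xi_i\,,\qquad u(0)=\varpi\,,
\end{equation}
where
\[
f_\bullet(u,\nabla u)=b(u,\nabla u)+\sum_{e=1}^d\Gamma(u)(\partial_eu,\partial_eu)\,.
\]
The unknown is an $\R^m$-valued function of $t\ge0$ and $x\in\T^d=(\R/2\pi\mathbb Z)^d$. The function $b$ is affine in its second argument, and $\Gamma(u)$ is a symmetric bilinear map $\R^m\times\R^m\to\R^m$. The coefficients $b,\Gamma,\sigma_i$ are smooth, with no growth condition. The noises are as follows.

\begin{assumption}\label{ass:noise}
We are in one of two cases.
\begin{itemize}
\item[(A)] $d=1$, $\X=\R\times\T$ and $\dn=3$.
\item[(B)] $d\in\{1,2,3\}$, $\X=\T^d$ and $\dn=d$, so that the noise does not depend on time.
\end{itemize}
Set $a=1-\dn/4$ and let $W_1,\dots,W_J$ be independent white noises on $\X$. Either $\xi_i=(1-\Delta)^{s/2}W_i$ for some $s\ge a$, or $\xi_i=\partial_1W_i$, in which case we put $s=1$.
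\end{assumption}

For $0\le s<a$, equation \eqref{eq:formal} falls within the local solution theory of regularity structures \cite{Hai14,BHZ19,CH16,BCCH21}. Chandra and Ferdinand \cite{CF24} treated the scalar equation in case (A) with the flow approach of Duch \cite{Duc25}; the condition $s<1/4$ is their condition $\alpha>1/4$. The equation stays subcritical for $s<2a$, but these theories all stop at $s=a$. From there on, the objects that are quadratic in the noise have infinite variance, and no counterterm can repair this. The same obstruction occurs for fractional Brownian motion at Hurst index $1/4$ \cite{CQ02}.

What lies beyond the threshold is known in several examples. Gerencs\'er and Toninelli \cite{GT25} found a Gaussian weak coupling limit for the KPZ equation. Hairer \cite{Hai25} showed that the KPZ equation driven by a mollification of $\eps^{3/4}\partial_xW$ converges in law to the KPZ equation driven by a new white noise, and he proved a counterpart for differential equations. Gerencs\'er and Hsu \cite{GH26} obtained such a result for the two-dimensional generalized parabolic Anderson model. Dareiotis and Gerencs\'er \cite{DG26} treated the nonlinear stochastic heat equation in It\^o form with noise $\partial_xW$. The mechanism, a central limit theorem for the diverging quadratic object, comes from these works.

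As far as we know, each of the existing nonlinear SPDE limits concerns one scalar equation and one choice of noise, and each has its own proof. We solve the problem for the whole class \eqref{eq:formal} and for all $s\ge a$. This includes the threshold $s=a$ and the supercritical range $s>2a$.

\subsection{Main results}

Let $\rho$ be a smooth function on $\R^2$ in case (A), or on $\R^d$ in case (B). We assume that it is even in space, supported in the unit ball, and of integral one. Write $\rho_\eps$ for its parabolic rescaling, with $\eps\in(0,1/3]$. Set
\[
\lambda_\eps=\eps^{s-a}\ \text{ if }s>a\,,\qquad\lambda_\eps=|\log\eps|^{-1/4}\ \text{ if }s=a\,.
\]
The \emph{rough problem} is
\begin{equation}\label{eq:rough}
(\partial_t-\Delta)u_\eps=f_\bullet(u_\eps,\nabla u_\eps)+\lambda_\eps\sum_i\sigma_i(u_\eps)\,\rho_\eps*\xi_i+\mathfrak c_\eps(u_\eps)\,,\qquad u_\eps(0)=\varpi\,.
\end{equation}

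To describe its limit, we introduce the covariant derivatives
\[
\nabla_{\sigma_i}\sigma_j=\D\sigma_j\,\sigma_i+\Gamma(\sigma_i,\sigma_j)
\]
and jointly Gaussian white noises $\eta_{ij}$ on $\X$ with
\begin{equation}\label{eq:eta}
\E\,\eta_{ij}(\phi)\eta_{i'j'}(\phi')=\big((\mathsf v_++\mathsf v_-)\delta_{ii'}\delta_{jj'}+(\mathsf v_+-\mathsf v_-)\delta_{ij'}\delta_{ji'}\big)\langle\phi,\phi'\rangle\,.
\end{equation}
The constants $\mathsf v_\pm$ are explicit. Write $q=(\omega,k)$ for the Fourier variable, with $\omega=0$ in case (B), and $\hat G(q)=(\mathrm i\omega+|k|^2)^{-1}$. Let $\mathsf s(k)=|k|^{2s}$, or $\mathsf s(k)=k_1^2$ when $\xi_i=\partial_1W_i$. If $s>a$, then
\begin{equation}\label{eq:v}
\mathsf v_+=\int\mathsf s^2|\hat\rho|^4(\operatorname{Re}\hat G)^2\frac{dq}{(2\pi)^{\dim\X}}\,,\qquad
\mathsf v_-=\int\mathsf s^2|\hat\rho|^4(\operatorname{Im}\hat G)^2\frac{dq}{(2\pi)^{\dim\X}}\,,
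\end{equation}
with integrals over $\R^{\dim\X}$. If $s=a$, then $\mathsf v_\pm=1/(4\pi)$ in case (A), while $\mathsf v_+=|\mathbb S^{d-1}|(2\pi)^{-d}$ and $\mathsf v_-=0$ in case (B). The \emph{white problem} is
\begin{equation}\label{eq:white}
(\partial_t-\Delta)\tilde u_\eps=f_\bullet(\tilde u_\eps,\nabla\tilde u_\eps)+\sum_{i,j}(\nabla_{\sigma_i}\sigma_j)(\tilde u_\eps)\,\rho_\eps*\eta_{ij}+\tilde{\mathfrak c}_\eps(\tilde u_\eps)\,,\qquad\tilde u_\eps(0)=\varpi\,.
\end{equation}
In both problems the counterterm is a finite linear combination of elementary differentials, with coefficients fixed by the BPHZ condition; see \eqref{eq:counterterm}.

Let $\|u\|_{\gamma,T}$ be the parabolic H\"older norm of exponent $\gamma$ on $[0,T]\times\T^d$. We set it equal to $\infty$ if $u$ does not exist up to time $T$. The first statement defines the limit. It is the usual local well-posedness of gKPZ with white noise and is not new, but our proof gives it at no extra cost.

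\begin{theorem}\label{thm:white}
Let $0<\gamma<a$ and let $\varpi\in C^{\gamma_0}(\T^d,\R^m)$ for some $\gamma_0>\gamma$. There are a time $T_*\in(0,\infty]$ and a function $u$ on $[0,T_*)\times\T^d$, both measurable with respect to $\eta$, such that for all $T,\theta>0$
\[
\lim_{\eps\downarrow0}\mathbb P\big(T<T_*,\ \|\tilde u_\eps-u\|_{\gamma,T}>\theta\big)=0\,.
\]
If $T_*<\infty$, then $\|u\|_{\gamma,t}\to\infty$ as $t\uparrow T_*$.
\end{theorem}

Our main result says that the rough problem converges in law to the same limit, up to its explosion time.

\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass:noise} hold, and let $\gamma,\varpi,u,T_*$ be as in Theorem~\ref{thm:white}. Let $\mathcal E$ be a sequence of values of $\eps$ tending to zero. One can realize $\eta$ and copies $W^\eps$, $\eps\in\mathcal E$, of $W$ on one probability space, so that the solutions $u_\eps$ of \eqref{eq:rough} driven by $W^\eps$ satisfy
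\[
\lim_{\eps\downarrow0,\ \eps\in\mathcal E}\mathbb P\big(T<T_*,\ \|u_\eps-u\|_{\gamma,T}>\theta\big)=0\qquad\text{for all }T,\theta>0\,.
\]
Moreover, $W^\eps$ converges to a family of white noises that is independent of $\eta$.
\end{theorem}

\begin{proof}[Proof of the main theorems]
Theorem~\ref{thm:force} provides the coupling and shows that the effective forces of the two problems have a common limit. Proposition~\ref{prop:stability} shows that the solution depends continuously on the effective force. The two are combined in Section~\ref{sec:solution}.
\end{proof}

\begin{remark}
For $m=J=1$, the limiting noise term is $\sqrt{2\mathsf v_+}\,(\sigma'\sigma+\Gamma\sigma^2)(u)$ times a standard white noise. The choices $\Gamma=\sigma=1$ and $\Gamma=0$ give the limits found in \cite{Hai25} and in \cite{GH26,DG26}, respectively. For systems, the antisymmetric part of $\eta$ acts along the Lie brackets $[\sigma_i,\sigma_j]$, as for the differential equations of \cite{Hai25}. This part is present in case (A) and absent in case (B). Covariant derivatives also organize the counterterms of gKPZ with white noise \cite{BGHZ22}.
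\end{remark}

\begin{remark}
The limit is independent of the original noise, so the convergence cannot hold in probability on the original space unless the limit is deterministic. At $s=a$, the constants $\mathsf v_\pm$ do not depend on the mollifier. Whether $T_*=\infty$ is a question about the white problem alone; see \cite{SS26} for scalar equations. We do not treat non-Gaussian noise, or the It\^o setting of \cite{DG26} in which only the space variable is mollified.
\end{remark}

\subsection{The flow approach}

The renormalization group approach to singular SPDEs \cite{Kup16,Duc25} rewrites the right-hand side of the equation as a functional $F_\mu$ of the solution averaged at scale $\mu$. This \emph{effective force} evolves in $\mu$ by a Polchinski equation \cite{Pol84}. The idea that we take from \cite{CF24} is to expand $F_\mu$ in non-local elementary differentials. The non-polynomial dependence on the solution then appears only in test functions, while the randomness is carried by finitely many universal coefficients. Since we work with systems, we index these by trees, as in \cite{CF25,BM25}. Following \cite{DGR23,CF24}, we truncate the flow and keep a remainder.

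These coordinates are well suited to variance blow-up. The problems \eqref{eq:rough} and \eqref{eq:white} are described by different trees, but their effective forces belong to the same space and solve the same flow equation. If each $\eta_{ij}$ is counted as two copies of $\xi$, they also have the same power counting. Only two shapes of tree then fail to have a variance that can be integrated along the flow. Their coefficients converge to white noises, and their elementary differentials add up to $\nabla_{\sigma_i}\sigma_j$. Every other part of the force is determined recursively by the flow equation and the BPHZ condition. The two limits therefore agree.

We use no estimate from the works just cited, and we depart from them in two places. First, we replace the cumulant flow of \cite{Duc25} by an averaging lemma based on the Gaussian Poincar\'e inequality. That inequality was brought into the theory of regularity structures in \cite{LOTT24,HS24}. Second, we use only stationary coefficients and place all boundary layers in the remainder. They are handled by norms that are $L^1$ in time, a device from \cite{Duc25,CF24}.

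\subsection{Notations}

Functions on $\R\times\T^d$ are viewed as periodic functions on $\R^{1+d}$. For $z=(t,x)$ we set $\|z\|=|t|^{1/2}+|x|$ and $z/\nu=(t/\nu^2,x/\nu)$, and we let $B(z,\nu)$ be the corresponding ball. We put $D=d+2$. For $e\in\{0,\dots,d\}$, we set $|e|=\mathbf 1_{e\ne0}$, and $\partial_0$ is the identity. A multi-index $\bk$ has parabolic length $|\bk|$, and
\[
|g|_{\nu,r}=\max_{|\bk|\le r}\nu^{|\bk|}\|\partial^\bk g\|_\infty\,,\qquad|g|_\nu=|g|_{\nu,22}\,.
\]
When only the values of $g$ on a ball of radius $C\nu$ matter, we take these norms on a slightly larger ball and insert a cutoff without comment. For a locally integrable $h$ we write $h(\phi)=\int h\phi$ and
\[
[h]_\nu(t)=\sup_{x\in\R^d}\ \sup\big\{\nu^{-D}|h(\phi)|:\ \operatorname{supp}\phi\subset B((t,x),\nu),\ |\phi|_\nu\le1\big\}\,.
\]

We write $\|X\|_p$ for the $L^p$ norm of a random variable. If $X$ belongs to the sum of the Wiener chaoses of order at most $n$, and $\mathcal DX$ is its Malliavin derivative, then \cite{NP12}
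\begin{equation}\label{eq:gauss}
\|X\|_p\lesssim_{n,p}\|X\|_2\,,\qquad\operatorname{Var}X\le\E\|\mathcal DX\|^2\le n\|X\|_2^2\,.
\end{equation}

Decreasing $\gamma_0$, we assume that $\gamma<\gamma_0<\min(2\gamma,a)$. We set $N=\lceil3/\gamma\rceil$, fix a small $\kappa>0$ depending on $a,\gamma,\gamma_0$, and put
\[
\bar a=a-\kappa>\gamma_0\,,\qquad\gamma'=\gamma_0-2\kappa>\gamma\,.
\]
Implicit constants do not depend on $\eps$ unless we say so.

\section{Setting up the flow approach}

We treat the two problems together and call either of them, for a given $\eps$, an \emph{approximation}. Its noise term is written $\sum_{i\in\mathcal I}f_i(u)\zeta_i$ and is given a weight $\mathsf w$:
\begin{itemize}
\item in the rough problem, $\mathcal I=\{1,\dots,J\}$, $f_i=\sigma_i$, $\zeta_i=\lambda_\eps\rho_\eps*\xi_i$ and $\mathsf w=1$;
\item in the white problem, $\mathcal I=\{1,\dots,J\}^2$, $f_{ij}=\nabla_{\sigma_i}\sigma_j$, $\zeta_{ij}=\rho_\eps*\eta_{ij}$ and $\mathsf w=2$.
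\end{itemize}
We regard $f_\bullet$ and the $f_i$ as functions of $y=(y_0,\dots,y_d)\in(\R^m)^{1+d}$, where $y_e$ stands for $\partial_eu$.

\subsection{The effective scale}

Let $G$ be the heat kernel on $\R^{1+d}$. Fix a smooth function $\chi$ that is even in $x$, supported in $B(0,1)$, and equal to one near the origin. For $\mu\in(0,1]$ set
\[
K_\mu(z)=\chi(z/\mu)G(z)\,,\qquad\dot K_\mu=\partial_\mu K_\mu\,,\qquad P_\mu=\delta_0-(\partial_t-\Delta)K_\mu\,,
\]
and put $K_0=0$. The functions $\dot K_\mu=\mu^{1-D}\dot K_1(\cdot/\mu)$ and $P_\mu=\mu^{-D}P_1(\cdot/\mu)$ are smooth and supported in $B(0,\mu)\cap\{t\ge0\}$, and $\int P_\mu=1$. If $(\partial_t-\Delta)u=f$ for $t>0$, then the effective field $u_\mu=P_\mu*u$ satisfies
\begin{equation}\label{eq:field}
\partial_\mu u_\mu=-\dot K_\mu*f\qquad\text{for }t>\mu^2\,.
\end{equation}

\subsection{Coordinates and the truncated flow}

\begin{definition}
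A \emph{tree} $\tau$ is a rooted tree on the vertex set $\{1,\dots,\#\tau\}$, with root $\rt$ and the following labels. Each vertex $v$ has a label $\mathfrak l(v)\in\mathcal I\cup\{\bullet\}$, and it is a \emph{noise vertex} if $\mathfrak l(v)\in\mathcal I$. Each $v\ne\rt$ is joined to its parent $v^-$ by an edge with label $e(v)\in\{0,\dots,d\}$. We call $v$ a \emph{gradient child} if $e(v)\neq0$. We require that noise vertices have no gradient children, and that other vertices have at most two. We set
\begin{gather*}
n(\tau)=\mathsf w\,\#\{\text{noise vertices}\}\,,\qquad l(\tau)=2\,\#\{v:\mathfrak l(v)=\bullet\}-\#\{\text{gradient children}\}\,,\\
|\tau|=-2+n(\tau)\bar a+l(\tau)\,.
\end{gather*}
The pair $(n,l)$ is the \emph{degree} of $\tau$, and $n+l$ is its \emph{order}. We only use trees of order at most $N$.
\end{definition}

We record some elementary facts. One has $\#\tau\le2n+l-1$, and $l\ge\#\tau+1$ if $n=0$. For small $\kappa$, one has $|\tau|<0$ exactly when $n\ge1$ and $na+l\le2$, and $|\tau|=0$ only for the single vertex $\bullet$. Cutting an edge with label $e$ gives two trees $\tau_1\ni\rt$ and $\tau_2$, whose orders do not exceed that of $\tau$, with
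\begin{equation}\label{eq:cut}
n=n_1+n_2\,,\qquad l=l_1+l_2-|e|\,,\qquad|\tau|=|\tau_1|+|\tau_2|+2-|e|\,.
\end{equation}

If $l=0$, every vertex labelled $\bullet$ has two gradient children. Hence the trees of degree $(1,0)$, $(2,0)$ or $(0,2)$ are single vertices, with two exceptions. Both occur in the rough problem and have degree $(2,0)$:
\begin{itemize}
\item a noise vertex with one child, which is a noise vertex;
\item a vertex $\bullet$ with two gradient children, both noise vertices.
\end{itemize}
We call these trees \emph{exceptional}.

\begin{definition}
Let $g=(g_v)_{v\in\tau}$ be a family of bounded functions. For a set $A$ of non-root vertices, keep the edges $(v^-,v)$ with $v\in A$ and contract all the others. This partitions $\tau$ into subtrees $B$, called blocks; let $[v]$ be the block containing $v$. Put $\theta_B=\zeta_i$ if $B$ is a single vertex labelled $i$, $\theta_B=1$ if it is a single vertex labelled $\bullet$, and $\theta_B=c_\eps(B)$ otherwise. The \emph{force coefficient} of $\tau$ is
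\begin{equation}\label{eq:Xi}
\Xi^\tau_\mu[g](z)=\sum_A\int\prod_{v\in A}\partial_{e(v)}K_\mu(z_{[v^-]}-z_{[v]})\prod_B\Big(\theta_B(z_B)\prod_{v\in B}g_v(z_B)\Big)\prod_{B\not\ni\rt}dz_B\,,
\end{equation}
where $z_{[\rt]}=z$. If $g_\rt$ has compact support, we write $\Xi^\tau_\mu(g)=\int\Xi^\tau_\mu[g](z)\,dz$.

The constants $c_\eps(\tau)$, for $\#\tau\ge2$, vanish when $|\tau|>0$. When $|\tau|<0$, they are defined recursively by the BPHZ condition \cite{BHZ19}
\begin{equation}\label{eq:bphz}
\E\,\Xi^\tau_1[1]=0\,.
\end{equation}
This is possible because the term $A=\emptyset$ of $\Xi_1^\tau[1]$ equals $c_\eps(\tau)$, and the other terms involve only smaller trees.
\end{definition}

The law of $\zeta$ is invariant under $x\mapsto-x$. By induction, $c_\eps(\tau)$ and $\E\,\Xi^\tau_\mu[1]$ therefore vanish when the number of gradient children is odd, that is, when $l(\tau)$ is odd. In particular $c_\eps(\tau)\ne0$ forces $l(\tau)=0$.

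For $v\neq\rt$, let $\tau_v$ be the subtree consisting of $v$ and its descendants. Differentiating \eqref{eq:Xi} gives
\begin{equation}\label{eq:flowXi}
\dot\Xi^\tau_\mu[g]:=\partial_\mu\Xi^\tau_\mu[g]=\sum_{v\ne\rt}\Xi^{\tau\setminus\tau_v}_\mu[g^{(v)}]\,,
\end{equation}
where $g^{(v)}$ is obtained from $g$ by multiplying $g_{v^-}$ by $\partial_{e(v)}\dot K_\mu*\Xi^{\tau_v}_\mu[g]$.

\begin{definition}
For a map $\bi:\tau\to\{1,\dots,m\}$, set
\[
\Upsilon^{\tau,\bi}_v=\Big(\prod_{v':\,v'^-=v}\frac{\partial}{\partial y^{\bi(v')}_{e(v')}}\Big)f^{\bi(v)}_{\mathfrak l(v)}\,.
\]
Let $\Psi=(\Psi_0,\dots,\Psi_d)$ be a smooth function with values in $(\R^m)^{1+d}$. The \emph{effective force} of degree $(n,l)$ is the $\R^m$-valued function with components
\begin{equation}\label{eq:F}
F^{n,l}_\mu[\Psi]^{\,\mathsf i}=\sum_{\tau\text{ of degree }(n,l)}\frac1{(\#\tau)!}\sum_{\bi:\,\bi(\rt)=\mathsf i}\Xi^\tau_\mu\big[(\Upsilon^{\tau,\bi}_v(\Psi))_{v\in\tau}\big]\,.
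\end{equation}
We write $F_\mu=\sum_{n+l\le N}F^{n,l}_\mu$.
\end{definition}

The product $\prod_v\Upsilon_v^{\tau,\bi}(\Psi(z_v))$ is the non-local elementary differential of $\tau$. It is a polynomial of degree at most $l(\tau)$ in $\Psi_1,\dots,\Psi_d$. Its local version is $\Upsilon^\tau(y)^{\mathsf i}=\sum_{\bi(\rt)=\mathsf i}\prod_v\Upsilon^{\tau,\bi}_v(y)$. The counterterm in both \eqref{eq:rough} and \eqref{eq:white} is
\begin{equation}\label{eq:counterterm}
\sum_{\#\tau\ge2}\frac{c_\eps(\tau)}{(\#\tau)!}\,\Upsilon^\tau\,,
\end{equation}
which is a function of $y_0$ alone. With this choice, $F_0[(\partial_eu)_e]$ is the right-hand side of the equation.

\begin{lemma}
Let $\D_e$ denote the derivative with respect to $\Psi_e$. Then
\begin{equation}\label{eq:flow}
\partial_\mu F^{n,l}_\mu[\Psi]=\sum_{e=0}^d\ \sum_{\substack{n_1+n_2=n\\l_1+l_2=l+|e|}}\D_eF^{n_1,l_1}_\mu[\Psi]\big(\partial_e\dot K_\mu*F_\mu^{n_2,l_2}[\Psi]\big)\,.
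\end{equation}
In every non-zero term, $2n_1+l_1$ and $2n_2+l_2$ are both smaller than $2n+l$.
\end{lemma}

\begin{proof}
A tree with a marked edge is the same as a partition of the vertex set into two trees $\tau_1,\tau_2$, together with a vertex of $\tau_1$ and a label $e$. The number of partitions with given sizes turns the weight $1/(\#\tau)!$ into $1/((\#\tau_1)!(\#\tau_2)!)$. Attaching $\tau_2$ to a vertex differentiates the factor $\Upsilon_v$ of that vertex with respect to $y_e$. If the attachment is not allowed, this derivative vanishes. So \eqref{eq:flow} follows from \eqref{eq:flowXi} and \eqref{eq:cut}. The last claim holds because every tree has $2n+l\ge2$.
\end{proof}

\subsection{Norms for the effective force}

\begin{definition}\label{def:norm}
For $M\ge1$, let $\mathcal C_\nu(M)$ be the convex set of those $\Psi$ with $|\Psi_e|_\nu\le M\nu^{(\gamma-1)|e|}$ for all $e$. Let $\|F\|_\nu$ be the smallest constant such that
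\begin{equation}\label{eq:Fnorm}
\big[\D_{e_1}\cdots\D_{e_r}F^{n,l}_\nu[\Psi](\Phi_1,\dots,\Phi_r)\big]_\nu(t)\le\|F\|_\nu\,\nu^{-2+n\bar a+l\gamma+(1-\gamma)(|e_1|+\dots+|e_r|)}
\end{equation}
for all $n+l\le N$, $r\in\{0,1,2\}$, $e_1,\dots,e_r$, $|t|\le M$, $\Psi\in\mathcal C_\nu(M)$ and $|\Phi_i|_\nu\le1$. We set
\[
\nn F_M=\sup_{\nu\in2^{-\mathbb N}}\nu^\kappa\|F\|_\nu+\Big(\int_0^1\nu^{2\kappa}\|F\|_\nu^2\,\frac{d\nu}\nu\Big)^{1/2}.
\]
\end{definition}

These seminorms make no reference to trees. They can therefore be applied to the difference between a rough force and a white force. The following result is proved in Sections~\ref{sec:prob} and~\ref{sec:ident}.

\begin{theorem}\label{thm:force}
Given $\mathcal E$, there is a coupling of $\eta$ and $(W^\eps)_{\eps\in\mathcal E}$ with the following properties. The $W^\eps$ converge to white noises independent of $\eta$. Let $F,F'$ be the forces of two approximations, each of them either white or rough, with parameters $\eps,\eps'$ that lie in $\mathcal E$ in the rough case. Then, for every $M$, $\nn F_M$ is almost surely finite, and $\nn{F-F'}_M\to0$ in probability as $\eps,\eps'\to0$.
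\end{theorem}

\section{Deterministic analysis}

For fixed $\eps$, each approximation has a unique maximal classical solution. On compact subintervals of its interval of existence, it is $\gamma_0$-H\"older and satisfies $|\nabla u|\lesssim_\eps t^{(\gamma-1)/2}$. It can be continued as long as $\|u\|_{\gamma,t}$ stays finite. These are standard facts about semilinear heat equations with quadratic growth in the gradient.

\subsection{Estimates on the remainder}

Fix a dyadic $\nu_0\le1$ and let $w(t)=\exp(-t/\nu_0^2)$. For $\nu\le\nu_0$, the weight $w$ varies by a bounded factor on time intervals of length $C\nu^2$. Define
\[
\|h\|_{\nu,\infty}=\sup_tw(t)[h]_\nu(t)\,,\qquad\|h\|_{\nu,1}=\int w(t)[h]_\nu(t)\,dt\,.
\]

\begin{lemma}\label{lem:norms}
For $\nu'\le\nu\le\nu_0$, and with constants that do not depend on $\nu_0$,
\begin{equation}\label{eq:mono}
[h]_\nu(t)\lesssim\nu^{-2}\int_{|t'-t|\le4\nu^2}[h]_{\nu'}(t')\,dt'\,,\qquad|\partial^\bk\dot K_\nu*h(t,x)|\lesssim\nu^{1-|\bk|}[h]_\nu(t)\,.
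\end{equation}
In particular $\|h\|_{\nu,p}\lesssim\|h\|_{\nu',p}$ for $p\in\{1,\infty\}$, and $\|h\|_{\nu,\infty}\lesssim\nu^{-2}\|h\|_{\nu,1}$.

Suppose that $h$ vanishes for $t<0$, and that $\|h\|_{\nu,\infty}\le A\nu^{\beta-2}$ for all $\nu\le\nu_0$, where $\beta\in(0,1)$. Then, again uniformly in $\nu_0$,
\begin{equation}\label{eq:schauder}
w\,|P_\nu*G*h|\lesssim A\,,\qquad w\,|\partial^\bk P_\nu*G*h|\lesssim A\nu^{\beta-|\bk|}\quad(\bk\ne0)\,.
\end{equation}
Moreover $\|G*h\|_{\beta,T}\lesssim_{\nu_0,T}A$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a bump function of integral one supported in $B(0,1)$. Writing $\phi=\int\phi\,\nu'^{-D}\varphi((\cdot-z')/\nu')\,dz'$ gives the first bound in \eqref{eq:mono}. The second follows from the scaling of $\dot K_\nu$.

For \eqref{eq:schauder}, use
\[
P_\nu*G=G-K_\nu=\int_\nu^{\nu_0}\dot K_{\nu'}\,d\nu'+(G-K_{\nu_0})\,.
\]
After applying $\partial^\bk$, the integral contributes $A\int_\nu^{\nu_0}\nu'^{\beta-1-|\bk|}d\nu'$. The kernel $G-K_{\nu_0}$ is smooth and vanishes for negative times. By scaling, the local $|\cdot|_{\nu_0}$ norm of $\partial^\bk(G-K_{\nu_0})$ has spatial integral $O(\nu_0^{-|\bk|})$, uniformly in time. Decompose this kernel with the same partition of unity and integrate the weight over the time lag. This gives a contribution of order $\nu_0^{-|\bk|}\cdot\nu_0^2\cdot A\nu_0^{\beta-2}$, which proves \eqref{eq:schauder}. The H\"older bound follows by taking $\nu=\|z-z'\|\wedge\nu_0$ and using $w|K_\nu*h|\lesssim A\nu^\beta$.
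\end{proof}

\begin{proposition}\label{prop:stability}
For every $M$ there is $M'$, and for every $L$ there is then a constant $C$, with the following properties. Let $u,u'$ solve two approximations with initial datum $\varpi$, whose forces satisfy $\nn F_{M'},\nn{F'}_{M'}\le L$. Let $T\le M$.
\begin{itemize}
\item[(a)] If $\|u\|_{\gamma,T}\le M$, then $\|u\|_{\gamma',T}\le C$.
\item[(b)] If $\|u\|_{\gamma,T},\|u'\|_{\gamma,T}\le M$, then $\|u-u'\|_{\gamma,T}\le C\nn{F-F'}_{M'}$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: the remainder equation.} Extend $u$ by $\varpi$ for $t<0$ and by the heat flow for $t>T$. The extension has $\gamma$-H\"older norm $O(M)$. Hence, for a suitable $M'$,
\[
\Psi_\nu:=(\partial_eP_\nu*u)_{e=0}^d\in\mathcal C_\nu(M')\qquad\text{for all }\nu\le1\,.
\]
We also take $M'$ large enough to cover all the times that occur below. Let $f=\mathbf 1_{[0,T]}(\partial_t-\Delta)u$. Fix a smooth $\vartheta$ equal to $0$ on $(-\infty,4N+2]$ and to $1$ on $[4N+3,\infty)$, and set
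\[
\vartheta_\nu(t)=\vartheta(t/\nu^2)\,\vartheta((T-t)/\nu^2)\,,\qquad R_\nu=f-\vartheta_\nu F_\nu[\Psi_\nu]\,.
\]
Trees have fewer than $2N$ vertices. So, on the support of $\vartheta_\nu$, the value of $F_\nu[\Psi_\nu]$ at time $t$ depends only on $u$ at times in $[t/2,t]$, and \eqref{eq:field} applies there.

We claim that, for fixed $\eps$, $R_\nu\to0$ in $L^1_tL^\infty_x$ as $\nu\to0$. The terms with $A=\emptyset$ in \eqref{eq:Xi} add up to $F_0[\Psi_\nu]$. On the support of $\vartheta_\nu$ this is $O_\eps(t^{\gamma-1})$, and it converges to $f$ locally uniformly on $(0,T)$. In any other term, put $\varsigma=\sum_{v\in A}(2-|e(v)|)\ge1$. Its kernels have total mass $O(\nu^\varsigma)$. It has degree at most $2+\varsigma$ in $\nabla P_\nu*u$, because it has $\#A+1$ blocks, each with $l(B)\le2$. Since $t\ge\nu^2$, such a term is $O_\eps(\nu^\gamma t^{\gamma-1})$. This proves the claim.

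Define
\[
\mathcal A_\nu h=\sum_e\D_eF_\nu[\Psi_\nu](\partial_e\dot K_\nu*h)\,,\qquad H_\nu=\mathcal A_\nu F_\nu[\Psi_\nu]-(\partial_\nu F_\nu)[\Psi_\nu]\,.
\]
By \eqref{eq:flow}, $H_\nu$ consists of those bilinear terms whose total order exceeds $N$. By \eqref{eq:field},
\begin{equation}\label{eq:R}
\partial_\nu R_\nu=\vartheta_\nu\mathcal A_\nu R_\nu+\vartheta_\nu H_\nu-(\partial_\nu\vartheta_\nu)F_\nu[\Psi_\nu]-\vartheta_\nu\mathcal A_\nu\big((1-\vartheta_\nu)F_\nu[\Psi_\nu]\big)\,.
\end{equation}

\emph{Step 2: proof of (a).} Take $\nu_0=1$. Every tree has $n\ge1$ or $l\ge2$. Thus $n\bar a+l\gamma\ge\gamma_0$, and $n\bar a+(l-|e|)\gamma\ge\gamma$ whenever $\D_eF^{n,l}\ne0$. From \eqref{eq:Fnorm}, \eqref{eq:mono} and $N\gamma\ge3$ we obtain
\begin{equation}\label{eq:three}
\begin{gathered}
\big[F_\nu[\Psi_\nu]\big]_\nu\lesssim\|F\|_\nu\,\nu^{\gamma_0-2}\,,\qquad[H_\nu]_\nu\lesssim\|F\|_\nu^2\,\nu^{N\gamma-3}\le\|F\|_\nu^2\,,\\
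[\mathcal A_\nu h]_\nu(t)\lesssim\|F\|_\nu\,\nu^{\gamma-3}\int_{|t'-t|\le C\nu^2}[h]_\nu(t')\,dt'\,.
\end{gathered}
\end{equation}
The last two terms of \eqref{eq:R} are supported at times within $O(\nu^2)$ of $\{0,T\}$. Their $\|\cdot\|_{\nu,1}$ norms therefore gain a factor $\nu^2$. Integrating \eqref{eq:R} and using Lemma~\ref{lem:norms},
\[
\|R_\nu\|_{\nu,1}\lesssim\int_0^\nu\Big(\|F\|_{\nu'}\,\nu'^{\gamma-1}\|R_{\nu'}\|_{\nu',1}+(1+\|F\|_{\nu'})^2\,\nu'^{\gamma_0-1}\Big)d\nu'\,.
\]
We have $\int_0^1\|F\|_\nu\nu^{\gamma-1}d\nu\lesssim L$, so Gronwall's lemma gives
\begin{equation}\label{eq:Rbound}
\|R_\nu\|_{\nu,1}\le C\nu^{\gamma'}\,.
\end{equation}
Since $f=R_\nu+\vartheta_\nu F_\nu[\Psi_\nu]$, we get $\|f\|_{\nu,\infty}\le C\nu^{\gamma'-2}$. This holds first for dyadic $\nu$, and then for all $\nu$ by Lemma~\ref{lem:norms}. Now (a) follows from $u=e^{t\Delta}\varpi+G*f$ and the last statement of that lemma.

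\emph{Step 3: proof of (b).} Primes now refer to $u'$. All constants in this step are independent of $\nu_0$, which is chosen at the end. Let
\[
\mathsf D=\sup_{\nu\le\nu_0}\nu^{2-\gamma}\|f-f'\|_{\nu,\infty}\,,
\]
which is finite by Step 2. Since $u-u'=G*(f-f')$, \eqref{eq:schauder} shows that on balls of radius $C\nu$ around time $t$,
\begin{equation}\label{eq:dPsi}
w(t)\,|\Psi_{\nu,e}-\Psi'_{\nu,e}|_\nu\lesssim\mathsf D\,\nu^{(\gamma-1)|e|}\,.
\end{equation}

Subtract the two copies of \eqref{eq:R} and telescope. One term is $\vartheta_\nu\mathcal A_\nu(R_\nu-R_\nu')$. In every other term, either one factor $F$ is replaced by $F-F'$, or one factor is evaluated at $\Psi_\nu$ and at $\Psi_\nu'$ and the difference is taken. In the first case we use \eqref{eq:Fnorm} for $F-F'$, noting that $w\lesssim1$ on the relevant times. In the second case we integrate a derivative along the segment $[\Psi'_\nu,\Psi_\nu]\subset\mathcal C_\nu(M')$. By \eqref{eq:Fnorm} and \eqref{eq:dPsi}, the corresponding bound in \eqref{eq:three} is then multiplied by $\mathsf D/w$. Any remaining factor $R'_\nu$ is bounded by \eqref{eq:Rbound}, which holds without the weight. With $X_\nu=1+\|F\|_\nu+\|F'\|_\nu$, this gives
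\[
\|R_\nu-R'_\nu\|_{\nu,1}\le C\int_0^\nu X_{\nu'}\Big(\nu'^{\gamma-1}\|R_{\nu'}-R'_{\nu'}\|_{\nu',1}+\nu'^{\gamma_0-1}\big(X_{\nu'}\mathsf D+\|F-F'\|_{\nu'}\big)\Big)d\nu'\,.
\]
Here we used $\gamma+\gamma'\ge\gamma_0$. By Gronwall's lemma and the Cauchy--Schwarz inequality,
\[
\|R_\nu-R'_\nu\|_{\nu,1}\le C\nu^{\gamma'}\big(\mathsf D+\nn{F-F'}_{M'}\big)\,.
\]
For dyadic $\nu$, the same telescoping bounds $\|\vartheta_\nu(F_\nu[\Psi_\nu]-F'_\nu[\Psi_\nu'])\|_{\nu,\infty}$ by $\nu^{-2}$ times the right-hand side. Therefore
\[
\mathsf D\le C\nu_0^{\gamma'-\gamma}\big(\mathsf D+\nn{F-F'}_{M'}\big)\,.
\]
Choose $\nu_0$ so that $C\nu_0^{\gamma'-\gamma}\le1/2$, and apply Lemma~\ref{lem:norms} to $G*(f-f')$.
\end{proof}

\subsection{Convergence of the solution}\label{sec:solution}

We deduce Theorems~\ref{thm:white} and~\ref{thm:main} from Theorem~\ref{thm:force}. Interpolation between the supremum norm and the $\gamma'$-H\"older norm, applied to $u-u(\cdot\wedge t)$, gives
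\[
\|u\|_{\gamma,t+h}\le\|u\|_{\gamma,t}+Ch^{(\gamma'-\gamma)/2}\|u\|_{\gamma',t+h}\,.
\]
In particular $t\mapsto\|u\|_{\gamma,t}$ is continuous for every approximation. In the setting of Proposition~\ref{prop:stability}, this has two consequences.
\begin{itemize}
\item[(i)] Before time $M$, the norm $\|u\|_{\gamma,t}$ needs a time at least $h(M,L)>0$ to pass from $M-1$ to $M$.
\item[(ii)] If $\|u\|_{\gamma,T}\le M-1$ and $C\nn{F-F'}_{M'}<1$, then $\|u'\|_{\gamma,T}\le M$ and (b) applies. Otherwise (b) would be contradicted at the first time when $\|u'\|_{\gamma,t}=M$.
\end{itemize}

By Theorem~\ref{thm:force}, we can choose a deterministic sequence $\mathcal E_0$ along which the white forces are almost surely Cauchy in $\nn\cdot_M$, for every integer $M$. They are then almost surely bounded. Define
\[
T_*=\sup\Big\{t:\ \liminf_{\eps\in\mathcal E_0}\|\tilde u_\eps\|_{\gamma,t}<\infty\Big\}\,.
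\]
By (i), $T_*>0$. By (ii), $(\tilde u_\eps)_{\eps\in\mathcal E_0}$ is Cauchy in $\|\cdot\|_{\gamma,t}$ for every $t<T_*$. We call its limit $u$. If $T_*$ were finite and $\|u\|_{\gamma,t}$ stayed bounded as $t\uparrow T_*$, then (i) would bound the $\tilde u_\eps$ beyond $T_*$, a contradiction.

Now take any sequence of approximations, white or rough, with $\eps\to0$. By Theorem~\ref{thm:force}, it has a subsequence whose forces are almost surely asymptotic, in every $\nn\cdot_M$, to those along $\mathcal E_0$. By (ii), the solutions along this subsequence converge to $u$ in $\|\cdot\|_{\gamma,T}$, almost surely on $\{T<T_*\}$. This proves both theorems. \qed

\section{Probabilistic analysis}\label{sec:prob}

In this section, a \emph{test function at scale $\mu$} is a function $\phi$ supported in a ball of radius $\mu$ with $|\phi|_{\mu,4}\le1$. A \emph{test family at scale $\mu$} is a family $(g_v)$ with $|g_v|_{\mu,4}\le1$ in which $g_\rt$ is a test function. All of these are deterministic. In case (B), pairing a field on $\X$ with $\phi$ means pairing it with $\int\phi\,dt$.

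\subsection{An averaging lemma}

\begin{lemma}\label{lem:average}
Let $\eps\le\nu\le\mu\le1$. Let $\mathcal G$ be the intersection of a ball of radius $2\mu$ with a parabolic grid of mesh comparable to $\nu$. For $\sz\in\mathcal G$, let $X_\sz$ be a polynomial of bounded degree in the noise that depends only on the restriction of $\zeta$ to $B(\sz,C\nu)$. Then
\[
\Big\|\sum_{\sz\in\mathcal G}(X_\sz-\E X_\sz)\Big\|_2\lesssim(\mu/\nu)^{D-\dn/2}\max_\sz\|X_\sz\|_2\,.
\]
\end{lemma}

\begin{proof}
If $\xi_i=(1-\Delta)^{s/2}W_i$, we view $X_\sz$ as a function of $\xi$. The covariance of $\xi$ is the scalar product of $\mathcal H=L^2_tH^s_x$ in case (A) and of $\mathcal H=H^s$ in case (B). In the remaining situations we view $X_\sz$ as a function of the white noises, and take $s=0$ in this proof. Since $\eps\le\nu$, the derivative $\mathcal DX_\sz$ is an element of $\mathcal H$ supported in the projection to $\X$ of $B(\sz,(C+1)\nu)$.

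Let $\phi_j$ be functions on $\T^d$ supported in balls of radius $C\nu$, whose doubles have bounded overlap. We claim that
\begin{equation}\label{eq:orth}
\Big\|\sum_j\phi_j\Big\|^2_{H^s}\lesssim\sum_j\|\phi_j\|_{H^s}^2\,.
\end{equation}
To see this, let $\|\phi\|_{s,\nu}=\|(\nu^{-2}-\Delta)^{s/2}\phi\|_{L^2}$, and let $\chi_j$ be a cutoff at scale $\nu$ equal to one on the support of $\phi_j$. The map $(h_j)\mapsto\sum_j\chi_jh_j$ is bounded from $\ell^2(\|\cdot\|_{s,\nu})$ to $\|\cdot\|_{s,\nu}$, uniformly in $\nu$. For integer $s$ this is the Leibniz rule, and the general case follows by interpolation. Next, $|\hat\phi_j(k)|^2\lesssim\nu^d\|\phi_j\|_{L^2}^2$. So, for small $c$ and $\nu$, the frequencies $|k|\le c/\nu$ carry at most half of $\|\phi_j\|^2_{L^2}$. It follows that $\|\phi_j\|_{s,\nu}\lesssim\|\phi_j\|_{H^s}$, and this bound is trivial when $\nu$ is not small. Since $\|\cdot\|_{H^s}\le\|\cdot\|_{s,\nu}$, we obtain \eqref{eq:orth}.

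In case (A), apply \eqref{eq:orth} at each time. Together with \eqref{eq:gauss}, this gives
\[
\operatorname{Var}\sum_\sz X_\sz\le\E\Big\|\sum_\sz\mathcal DX_\sz\Big\|^2\lesssim\sum_\sz\|X_\sz\|_2^2\,,
\]
and there are $O((\mu/\nu)^3)$ terms. In case (B), apply the same argument to each of the $O((\mu/\nu)^2)$ time layers of $\mathcal G$, which have $O((\mu/\nu)^d)$ points each, and use the triangle inequality.
\end{proof}

\subsection{The second order noise}

Let $\bar dq$ be the Plancherel measure on the dual of $\X$. Write $\|q\|=|\omega|^{1/2}+|k|$, $\langle q\rangle_\mu=\|q\|+\mu^{-1}$ and $\langle q\rangle=\langle q\rangle_1$. A ball of radius $R\ge1$ has measure $O(R^\dn)$. In the rough problem, the spectral density of $\zeta_i$ is
\[
S_\eps(q)=\lambda_\eps^2\,(1+|k|^2)^s\,|\hat\rho(\eps^2\omega,\eps k)|^2\,,
\]
with $k_1^2$ in place of $(1+|k|^2)^s$ when $\xi_i=\partial_1W_i$. Hence
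\begin{equation}\label{eq:S}
S_\eps(q)\lesssim\bar S_\eps(q):=\lambda_\eps^2\langle q\rangle^{2s}(1+\eps\|q\|)^{-4s-4}\lesssim\langle q\rangle^{2a}\,,\qquad\int\bar S_\eps(q)^2\langle q\rangle^{-4}\,\bar dq\lesssim1\,.
\end{equation}
The last bound uses $4a+\dn=4$, and it is what determines $\lambda_\eps$. Also $\bar S_\eps\to0$ locally uniformly.

In both problems, Plancherel's identity now gives, for a test function $\phi$ at scale $\mu$,
\begin{equation}\label{eq:first}
\|\zeta_i(\phi)\|_2\lesssim\mu^{D+\mathsf wa-2}\,,\qquad\|\zeta_i(z)\|_2\lesssim\eps^{\mathsf wa-2}\,.
\end{equation}
In the rough problem, $\zeta_i(\phi)\to0$ in $L^2$ by dominated convergence. The rest of this subsection concerns the rough problem.

For a function $\sk(q,q')$, let $Z^{ij}_\sk$ be the centred bilinear expression in $(\zeta_i,\zeta_j)$ with symbol $\sk$. For instance, $\sk(q,q')=\hat K_1(q)$ gives
\[
Y_{ij}:=\zeta_j\,K_1*\zeta_i-\E[\zeta_j\,K_1*\zeta_i]\,.
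\]
Since $\hat K_\mu=\hat G\,(1-\hat P_\mu)$ and $\|K_\mu\|_{L^1}\lesssim\mu^2$, we have
\begin{equation}\label{eq:Khat}
|\hat K_\mu(q)|\lesssim\langle q\rangle_\mu^{-2}\,,\qquad\hat K_\mu(q+r)=\hat G(q)+o(\|q\|^{-2})\quad\text{as }q\to\infty\,,
\end{equation}
where $r$ and $\mu$ are fixed in the second statement.

\begin{lemma}\label{lem:second}
Suppose that $|\sk(q,q')|\lesssim\langle q\rangle_\mu^{-2}+\langle q'\rangle_\mu^{-2}$, and let $\phi$ be a test function at scale $\mu$. Then
\[
\|Z^{ij}_\sk(\phi)\|_2\lesssim\mu^{D+2a-2}\,.
\]
If moreover $\sk(q,r-q)=o(\|q\|^{-2})$ as $q\to\infty$ for every $r$, then $Z^{ij}_\sk(\phi)\to0$ in $L^2$ as $\eps\to0$.
\end{lemma}

\begin{proof}
By Wick's theorem,
\[
\|Z^{ij}_\sk(\phi)\|_2^2\le2\int|\hat\phi(r)|^2\int S_\eps(q)S_\eps(r-q)|\sk(q,r-q)|^2\,\bar dq\,\bar dr\,.
\]
Split the inner integral at $\|q\|=2\|r\|+1/\mu$. By \eqref{eq:S}, the lower part is at most a constant times $\mu^4(\|r\|+1/\mu)^{4a+\dn}=(1+\mu\|r\|)^4$. In the upper part $\|r-q\|\asymp\|q\|$, so it is $O(1)$ by \eqref{eq:S}. Since
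\[
\int(1+\mu\|r\|)^4|\hat\phi(r)|^2\,\bar dr\lesssim\mu^{2D-\dn}\qquad\text{and}\qquad\dn/2=2-2a\,,
\]
the first claim follows.

For the second, fix $r$. Any bounded set of $q$ contributes $o(1)$ to the inner integral as $\eps\to0$. The complement of a large ball contributes little, uniformly in $\eps$, by the hypothesis and \eqref{eq:S}. We conclude by dominated convergence in $r$.
\end{proof}

\begin{lemma}\label{lem:clt}
As $\eps\to0$, the pair $(W,Y)$ converges to $(W,\eta)$ in the sense of finite-dimensional distributions, where $\eta$ is independent of $W$ and has covariance \eqref{eq:eta}.
\end{lemma}

\begin{proof}
By Wick's theorem, $Y_{ij}$ and $Y_{i'j'}$ have cross spectral density $\delta_{ii'}\delta_{jj'}A_\eps(r)+\delta_{ij'}\delta_{ji'}B_\eps(r)$, where
\begin{align*}
A_\eps(r)&=\int S_\eps(q)S_\eps(r-q)\,|\hat K_1(q)|^2\,\bar dq\,,\\
B_\eps(r)&=\int S_\eps(q)S_\eps(r-q)\,\hat K_1(q)\hat K_1(q-r)\,\bar dq\,.
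\end{align*}
Both are $O(\langle r\rangle^4)$, by the previous proof. Fix $r$. Bounded sets of $q$ do not contribute in the limit, so by \eqref{eq:Khat} we may replace the kernels by $|\hat G|^2$ and $\hat G^2$ outside a fixed ball.

Suppose that $s>a$. The regions $\|q\|\le\theta/\eps$ and $\|q\|\ge1/(\theta\eps)$ contribute $o(1)$ as $\eps\to0$ and then $\theta\to0$. On the remaining region, rescale $q$ by $\eps$. The powers of $\eps$ cancel, and we obtain Riemann sums for $\int\mathsf s^2|\hat\rho|^4|\hat G|^2$ and $\int\mathsf s^2|\hat\rho|^4\hat G^2$.

Suppose that $s=a$. The complement of $\{1/\theta\le\|q\|\le\theta/\eps\}$ contributes $O_\theta(\lambda_\eps^4)$, and $\hat\rho=1+O(\theta)$ on that set. The limits are therefore the coefficients of $|\log\eps|$ in the integrals of $|k|^{4a}|\hat G|^2$ and $|k|^{4a}\hat G^2$ over $1\le\|q\|\le1/\eps$. In case (A), they are computed from
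\[
\int(\operatorname{Re}\hat G)^2d\omega=\int(\operatorname{Im}\hat G)^2d\omega=\frac\pi{2k^2}\,.
\]
In case (B), the integrand is $|k|^{-d}$. As $\operatorname{Im}\hat G^2$ is odd in $\omega$, in all cases $A_\eps(r)\to\mathsf v_++\mathsf v_-$ and $B_\eps(r)\to\mathsf v_+-\mathsf v_-$. So the covariances converge to \eqref{eq:eta}.

Write $\zeta_i=QW_i$, and let $\Lambda$ be the Fourier multiplier $\langle q\rangle$. Then $Y_{ij}(\phi)$ is the centred quadratic form in $W$ associated with the operator $Q^*\phi K_1Q$ on $L^2(\X)$. The operator $\Lambda\phi\Lambda^{-1}$ is bounded for smooth $\phi$. Hence
\[
\|Q^*\phi K_1Q\|\le\|Q\Lambda^{-1}\|\,\|\Lambda\phi\Lambda^{-1}\|\,\|\Lambda K_1Q\|\lesssim\sup_qS_\eps(q)\langle q\rangle^{-2}\longrightarrow0\,,
\]
by \eqref{eq:S} and $a<1$. By the spectral theorem, a fixed real linear combination of values of $Y$ and $W$ has the form $\sum_j(\alpha_j(\mathsf N_j^2-1)+\beta_j\mathsf N_j)$, with independent standard Gaussians $\mathsf N_j$. Here $\max_j|\alpha_j|\to0$, $\sum\alpha_j^2$ converges, and $\sum\beta_j^2$ does not depend on $\eps$. The expectation of the exponential of $\mathrm i$ times this variable equals
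\[
\prod_j\frac{\exp(-\mathrm i\alpha_j)}{\sqrt{1-2\mathrm i\alpha_j}}\exp\Big(-\frac{\beta_j^2}{2(1-2\mathrm i\alpha_j)}\Big)=\exp\Big(-\sum_j\alpha_j^2-\frac12\sum_j\beta_j^2\Big)+o(1)\,.
\]
This proves the lemma.
\end{proof}

\subsection{Bounds on the force coefficients}

Let $\#\tau\ge2$. Put $\sa^\tau_\nu=\E\,\Xi^\tau_\nu[1]$ if $|\tau|<0$, and $\sa_\nu^\tau=0$ otherwise. By stationarity, this is a constant. Put $Z^\tau_\nu=\Xi^\tau_\nu[1]-\sa^\tau_\nu$ if $\tau$ is exceptional, and $Z^\tau_\nu=0$ otherwise. The \emph{local part} of $\Xi^\tau_\nu(g)$ is
\[
\mathcal L^\tau_\nu(g)=\sa^\tau_\nu\int\prod_vg_v+Z^\tau_\nu\Big(\prod_vg_v\Big)\,.
\]
For the two shapes of exceptional tree, $Z^\tau_\nu$ is of the form $Z^{ij}_\sk$, with
\begin{equation}\label{eq:symbols}
\sk(q,q')=\hat K_\nu(q)\qquad\text{and}\qquad\sk(q,q')=-k_ek'_{e'}\hat K_\nu(q)\hat K_\nu(q')
\end{equation}
respectively. Both symbols satisfy the first hypothesis of Lemma~\ref{lem:second} at scale $\nu$.

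\begin{proposition}\label{prop:coeff}
There is $\delta\in(0,1]$ such that the following holds in both problems, uniformly in $\eps$, in $0<\nu\le\mu\le1$, and in test families $g$ at scale $\mu$. For every tree,
\begin{equation}\label{eq:bound}
\|\Xi^\tau_\mu(g)\|_2\lesssim\mu^{D+|\tau|}\,.
\end{equation}
If $\#\tau\ge2$, then also $|\sa^\tau_\nu|\lesssim\nu^{|\tau|}$, $|c_\eps(\tau)|\lesssim\eps^{|\tau|}$, and
\begin{equation}\label{eq:local}
\|\Xi^\tau_\nu(g)-\mathcal L^\tau_\nu(g)\|_2\lesssim\mu^{D+|\tau|}(\nu/\mu)^\delta\,.
\end{equation}
\end{proposition}

\begin{proof}
We use induction on $\#\tau$. For a single vertex, \eqref{eq:bound} is either trivial or follows from \eqref{eq:first}. Let $\#\tau\ge2$ and set $\bar\nu=\nu\vee(\eps\wedge\mu)$.

\emph{Step 1: one cell.} We show that, for test families $g$ at scale $\bar\nu$,
\begin{equation}\label{eq:cell}
\|\dot\Xi^\tau_\nu(g)\|_2\lesssim\bar\nu^{D+|\tau|-1}\,.
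\end{equation}
Suppose first that $\bar\nu=\nu$. There is a Schwartz function $\mathsf h_e$ on $\R^{1+d}$ such that
\begin{equation}\label{eq:factor}
\partial_e\dot K_\nu(z-z')=\nu^{1-|e|-D}\int\mathsf h_e(p)\exp(\mathrm ip\cdot z/\nu)\exp(-\mathrm ip\cdot z'/\nu)\,dp\,.
\end{equation}
Insert this in \eqref{eq:flowXi}, together with a cutoff that restricts $z'$ to a ball of radius $C\nu$. Each term becomes an integral over $p$ of products $\Xi^{\tau_1}_\nu(g')\,\Xi^{\tau_2}_\nu(g'')$. The families $g',g''$ are deterministic, and their norms at scale $\nu$ grow polynomially in $p$. By H\"older's inequality, \eqref{eq:gauss} and the induction hypothesis, we get the bound $\nu^{1-|e|-D}\nu^{D+|\tau_1|}\nu^{D+|\tau_2|}$. By \eqref{eq:cut}, this is \eqref{eq:cell}.

Suppose next that $\nu<\bar\nu$, so that $\bar\nu\le\eps$. We estimate the derivative of \eqref{eq:Xi} directly. Only terms with $A\ne\emptyset$ contribute. Their kernels have total mass $O(\nu^{\varsigma-1})$, where $\varsigma=\sum_{v\in A}(2-|e(v)|)\ge1$. Every block with $\theta_B\neq0$ has $|B|\le0$. By \eqref{eq:first} and the induction hypothesis, it satisfies $\|\theta_B(z)\|_p\lesssim\eps^{|B|}\le\bar\nu^{|B|}$. Since $|\tau|=\varsigma+\sum_B|B|$, we again obtain \eqref{eq:cell}.

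\emph{Step 2: the constants.} Let $|\tau|<0$. Taking $g_v=1$ for $v\ne\rt$ in \eqref{eq:cell} gives $|\dot\sa^\tau_\nu|\lesssim\bar\nu^{|\tau|-1}$. For $\mu=1$ this reads $|\dot\sa^\tau_\nu|\lesssim(\nu\vee\eps)^{|\tau|-1}$. By \eqref{eq:bphz},
\[
\sa^\tau_\nu=-\int_\nu^1\dot\sa^\tau_{\nu'}\,d\nu'\,,\qquad c_\eps(\tau)=\sa^\tau_0\,,
\]
and the bounds on the constants follow.

\emph{Step 3: the mean.} Let $g$ be a test family at scale $\mu$. Decompose $g_\rt=\sum_{\sz\in\mathcal G}\varphi_\sz g_\rt$, using a partition of unity at scale $\bar\nu$ that consists of translates of one function, even in space. There are $O((\mu/\bar\nu)^D)$ cells. We claim that
\begin{equation}\label{eq:mean}
\Big|\E\,\dot\Xi^\tau_\nu(g)-\dot\sa^\tau_\nu\int\prod_vg_v\Big|\lesssim\mu^D\bar\nu^{|\tau|-1}(\bar\nu/\mu)^\beta\,,
\end{equation}
where $\beta=0$ if $|\tau|>0$, and $\beta=2-l(\tau)\in\{1,2\}$ if $|\tau|<0$.

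For $|\tau|>0$, sum \eqref{eq:cell} over the cells. For $|\tau|<0$, expand each $g_v$ around the centre $\sz=(\mathsf t,\mathsf x)$ of the cell. On $B(\sz,C\bar\nu)$,
\begin{equation}\label{eq:taylor}
|g_v-g_v(\sz)|_{\bar\nu,4}\lesssim\bar\nu/\mu\,,\qquad|g_v-g_v(\sz)-\nabla g_v(\sz)\cdot(x-\mathsf x)|_{\bar\nu,4}\lesssim(\bar\nu/\mu)^2\,.
\end{equation}
The zeroth order terms cancel on the left of \eqref{eq:mean}. So \eqref{eq:cell} gives the claim with $\beta=1$. If $l(\tau)=0$, then every non-zero term of \eqref{eq:Xi} has an even number of kept edges with $e(v)\ne0$. The first order terms are then odd under the reflection $x\mapsto2\mathsf x-x$, which preserves the law of $\zeta$. They vanish, and we obtain $\beta=2$. In every case $|\tau|+\beta>0$.

\emph{Step 4: the fluctuations.} We claim that the centred part of $\dot\Xi^\tau_\nu(g)-\dot Z^\tau_\nu(\prod_vg_v)$ has $L^2$ norm at most a constant times
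\begin{equation}\label{eq:fluct}
\mu^D\bar\nu^{|\tau|-1}(\bar\nu/\mu)^{\beta'}\,,
\end{equation}
where $\beta'=\dn/2+1$ if $\tau$ is exceptional and $\beta'=\dn/2$ otherwise. If $\eps>\mu$, then $\bar\nu=\mu$ and this follows from \eqref{eq:cell}.

Otherwise $\eps\le\bar\nu$, and the contribution of the cell $\sz$ depends only on $\zeta$ in $B(\sz,C\bar\nu)$. By \eqref{eq:cell}, it has norm $O(\bar\nu^{D+|\tau|-1})$. If $\tau$ is exceptional, then $\dot Z^\tau_\nu(\prod_v g_v)$ is the centred part of $\dot\Xi_\nu^\tau(\prod_vg_v,1,\dots,1)$. The zeroth order terms of the two expressions then cancel in each cell, and \eqref{eq:taylor} gives a further factor $\bar\nu/\mu$. Lemma~\ref{lem:average} now yields \eqref{eq:fluct}.

We check that $|\tau|+\beta'>0$. One has $|\tau|+\dn/2=n\bar a+l-2a$. A non-exceptional tree with at least two vertices has $n\ge3$, or $n,l\ge1$, or $l\ge3$. In each case this quantity is positive for small $\kappa$, because $a<1$. For an exceptional tree, $|\tau|+\beta'=1-2\kappa$.

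\emph{Step 5: conclusion.} Let $\delta\in(0,1]$ be a lower bound for $|\tau|+\beta$ and $|\tau|+\beta'$ over all trees. By \eqref{eq:mean} and \eqref{eq:fluct},
\[
\big\|\partial_\nu\big(\Xi^\tau_\nu(g)-\mathcal L^\tau_\nu(g)\big)\big\|_2\lesssim\mu^{D+|\tau|}\,\bar\nu^{-1}(\bar\nu/\mu)^\delta\le\mu^{D+|\tau|}\,\nu^{-1}(\nu/\mu)^\delta\,.
\]
At $\nu=0$, both $\Xi_\nu^\tau(g)$ and $\mathcal L_\nu^\tau(g)$ equal $c_\eps(\tau)\int\prod_vg_v$. Integration therefore gives \eqref{eq:local}. Finally, \eqref{eq:bound} follows from \eqref{eq:local} at $\nu=\mu$, together with Step 2 and Lemma~\ref{lem:second}.
\end{proof}

We next remove the restriction to deterministic test families. Let $\mathcal X_\nu$ be the supremum of $\nu^{-D-|\tau|}|\Xi^\tau_\nu(g)|$ over all trees and all families with $|g_v|_{\nu,20}\le1$ and $\operatorname{supp}g_\rt\subset B((t,x),\nu)$, where $|t|\le M$.

\begin{lemma}\label{lem:pathwise}
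For every $p\ge2$ one has $\|\mathcal X_\nu\|_p\lesssim\nu^{-D/p}$. Moreover $\|F\|_\nu\lesssim\mathcal X_\nu$, with constants depending on $M$.
\end{lemma}

\begin{proof}
By periodicity, we may assume that all the relevant points lie well inside one of $O(\nu^{-D})$ fixed parabolic boxes of size $C\nu$. Cut off each $g_v$ inside this box and expand it in a Fourier series, indexed by $\mathsf j\in\mathbb Z^{1+d}$. The coefficients are $O((1+|\mathsf j|)^{-10})$. The basis functions, multiplied by a fixed cutoff, have $|\cdot|_{\nu,4}$ norm $O((1+|\mathsf j|)^4)$. As $d\le3$, the resulting series converges in $L^p$, by \eqref{eq:bound} and \eqref{eq:gauss}. So the supremum over one box has $L^p$ norm $O(1)$, and the maximum over all boxes costs a factor $\nu^{-D/p}$.

For the second claim, insert the elementary differentials and their derivatives in \eqref{eq:F}. After applying $\D_{e_1}\cdots\D_{e_r}$, they are polynomials of degree at most $l-\sum_i|e_i|$ in $\Psi_1,\dots,\Psi_d$. This gives the power $|\tau|+(\gamma-1)(l-\sum_i|e_i|)$ of $\nu$, which is the one in \eqref{eq:Fnorm}.
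\end{proof}

\section{Identification of the limiting force}\label{sec:ident}

This section proves Theorem~\ref{thm:force}. We first construct the coupling. Evaluate $(W,Y)$ on a countable dense family of test functions, and apply Lemma~\ref{lem:clt} and Skorokhod's representation theorem along $\mathcal E$. This produces $\eta$ and copies $W^\eps$ of $W$, and these copies converge to white noises independent of $\eta$. By Lemma~\ref{lem:second} and \eqref{eq:gauss}, the fields $Y$ built from $W^\eps$ satisfy
\begin{equation}\label{eq:Yconv}
Y_{ij}(\phi)\longrightarrow\eta_{ij}(\phi)\qquad\text{in every }L^p\,,\text{ for every }\phi\in C_c^\infty\,.
\end{equation}
The bounds of Section~\ref{sec:prob} involve one approximation at a time, so they hold under this coupling.

Below, $\Psi$ is deterministic and smooth, and it is bounded together with all its derivatives. We also fix $\phi\in C_c^\infty$ and $\mu\in(0,1]$. Constants may depend on $\Psi$, $\phi$ and $\mu$. All the random variables considered are bounded in every $L^p$, so convergence in $L^2$ implies convergence in every $L^p$.

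\begin{lemma}\label{lem:base}
In both problems, as $\eps\to0$,
\[
F^{1,0}_\mu[\Psi](\phi)\to0\,,\qquad F^{2,0}_\mu[\Psi](\phi)\to\sum_{i,j}\eta_{ij}\big(\phi\,(\nabla_{\sigma_i}\sigma_j)(\Psi_0)\big)\qquad\text{in }L^2\,.
\]
\end{lemma}

\begin{proof}
In the white problem, $F^{1,0}=0$ and $F^{2,0}_\mu[\Psi]=\sum_{i,j}(\nabla_{\sigma_i}\sigma_j)(\Psi_0)\,\rho_\eps*\eta_{ij}$, so the claim is clear. In the rough problem, the first limit was noted after \eqref{eq:first}.

Let $\tau$ be exceptional. Cutting any edge of $\tau$ isolates a noise vertex. By \eqref{eq:factor} and dominated convergence, $\dot\Xi^\tau_\nu(g)\to0$ in $L^2$ for every fixed $\nu>0$ and every $g$. The same then holds for $\dot{\mathcal L}^\tau_\nu(g)$, and $\sa^\tau_\mu=-\int_\mu^1\dot\sa^\tau_\nu\,d\nu\to0$. By \eqref{eq:local},
\[
\Xi^\tau_\mu(g)-\mathcal L^\tau_\mu(g)=\int_\nu^\mu\big(\dot\Xi^\tau_{\nu'}(g)-\dot{\mathcal L}^\tau_{\nu'}(g)\big)\,d\nu'+O(\nu^\delta)
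\]
in $L^2$, uniformly in $\eps$. Letting $\eps\to0$ and then $\nu\to0$, we find that $\Xi^\tau_\mu(g)-Z^\tau_\mu(\prod_vg_v)\to0$.

We now sum over the exceptional trees in \eqref{eq:F}. Up to an error that tends to zero, $F^{2,0}_\mu[\Psi](\phi)$ equals
\[
\sum_{i,j}Z^{ij}_{\sk_1}\big(\phi\,(\D\sigma_j\,\sigma_i)(\Psi_0)\big)+\sum_{i,j}Z^{ij}_{\sk_2}\big(\phi\,\Gamma(\sigma_i,\sigma_j)(\Psi_0)\big)\,,
\]
where, by \eqref{eq:symbols}, $\sk_1=\hat K_\mu(q)$ and $\sk_2=-k\cdot k'\,\hat K_\mu(q)\hat K_\mu(q')$. The identity
\[
|k|^2\hat G(q)\hat G(-q)=\tfrac12\big(\hat G(q)+\hat G(-q)\big)
\]
and \eqref{eq:Khat} show that both $\sk_1-\hat K_1(q)$ and $\sk_2-\frac12(\hat K_1(q)+\hat K_1(q'))$ satisfy the second hypothesis of Lemma~\ref{lem:second}. We may therefore replace $Z^{ij}_{\sk_1}$ by $Y_{ij}$, and $Z^{ij}_{\sk_2}$ by $\frac12(Y_{ij}+Y_{ji})$. Since $\Gamma$ is symmetric, the claim follows from \eqref{eq:Yconv}.
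\end{proof}

\begin{lemma}\label{lem:induction}
Consider any sequence of approximations with $\eps\to0$, in which rough and white ones may be mixed. For every degree $(n,l)$, the variable $F^{n,l}_\mu[\Psi](\phi)$ converges in $L^2$. So do its derivatives with respect to $\Psi$, in fixed smooth directions.
\end{lemma}

\begin{proof}
The statement about derivatives follows from the first one, applied to all $\Psi$. Indeed, by \eqref{eq:bound}, a derivative differs from a finite difference of step $h$ by $O(h)$ in $L^2$, uniformly in $\eps$.

We prove the first statement by induction on $2n+l$. The force $F^{0,2}_\mu[\Psi]=f_\bullet(\Psi)$ is the same for all approximations, and Lemma~\ref{lem:base} covers the degrees $(1,0)$ and $(2,0)$. In any other degree, all the trees of both problems have at least two vertices and are not exceptional. Summing \eqref{eq:local} over them gives, for $\nu\le\mu$,
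\begin{equation}\label{eq:recursion}
F^{n,l}_\mu[\Psi](\phi)=\int_\nu^\mu\partial_{\nu'}F^{n,l}_{\nu'}[\Psi](\phi)\,d\nu'+\int\phi(z)\,\mathsf A_\nu(\Psi_0(z))\,dz+O(\nu^\delta)
\end{equation}
in $L^2$, uniformly in $\eps$. Here $\mathsf A_\nu=\sum_\tau\sa^\tau_\nu\Upsilon^\tau/(\#\tau)!$. This function vanishes unless $l=0$ and $n\bar a<2$. In that case, \eqref{eq:bphz} gives
\begin{equation}\label{eq:A}
\mathsf A_\nu(y_0)=-\int_\nu^1\E\,\partial_{\nu'}F^{n,0}_{\nu'}[(y_0,0,\dots,0)]\,d\nu'\,,
\end{equation}
where the force is evaluated at a constant function.

The identities \eqref{eq:flow}, \eqref{eq:recursion} and \eqref{eq:A} do not involve trees, and they are the same for the two problems. Insert \eqref{eq:factor} in \eqref{eq:flow}. This expresses $\partial_{\nu'}F^{n,l}_{\nu'}[\Psi](\phi)$ as an integral of products of two variables, each of which converges in $L^4$ by the induction hypothesis. By \eqref{eq:bound}, dominated convergence applies to this integral, and also to the integrals over $\nu'\ge\nu$ and over $z$. So, for fixed $\nu$, the first two terms on the right of \eqref{eq:recursion} converge. Since $\nu$ is arbitrary, the left-hand side is Cauchy in $L^2$.
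\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:force}]
Fix $M$ and $p>\max(2,D/\kappa)$. By Lemma~\ref{lem:pathwise},
\begin{equation}\label{eq:dom}
\big\|\,\|F\|_\nu\big\|_p\lesssim\nu^{-D/p}
\end{equation}
for every approximation. Minkowski's inequality then shows that $\nn F_M$ is bounded in $L^p$.

Fix $\nu$. By locality and periodicity, the functions $\Psi,\Phi_1,\Phi_2,\phi$ that enter \eqref{eq:Fnorm} may be restricted to a fixed compact set. They are bounded in $|\cdot|_{\nu,22}$, so by the Arzel\`a--Ascoli theorem they form a totally bounded set for $|\cdot|_{\nu,20}$. By \eqref{eq:F}, the expressions in \eqref{eq:Fnorm} are Lipschitz functions of these arguments for the latter norm, with constant $C_\nu\mathcal X_\nu$. This constant is bounded in $L^p$, uniformly in $\eps$. At the finitely many points of a net, the difference between two approximations tends to zero in $L^p$, by Lemma~\ref{lem:induction}. Hence $\|F-F'\|_\nu\to0$ in $L^p$ as $\eps,\eps'\to0$, for each $\nu$.

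Finally, \eqref{eq:dom} allows us to use dominated convergence in the sum over dyadic $\nu$ and in the integral over $\nu$. This gives $\nn{F-F'}_M\to0$ in $L^p$.
\end{proof}

\end{document}
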